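# Goldstone normal coordinates for the dilute Bose gas in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Michoel and Verbeure constructed the normal coordinates of the Goldstone boson in two exactly solvable approximations to the Bose gas. We construct them for the full three-dimensional Hamiltonian, with a bounded repulsive potential or with hard spheres. The thermodynamic limit is taken before the dilute limit. For all but a vanishing fraction of momenta, the density and order-parameter fluctuations converge to independent canonical pairs in the Bogoliubov vacuum, and the many-body time evolution converges to that of harmonic oscillators. In particular, the dynamic structure factor concentrates on the Bogoliubov dispersion curve.

## 1. Introduction

Michoel and Verbeure [MV1] proved that the ground-state fluctuations of the density and of the order parameter form a Gaussian canonical pair, which evolves as a decoupled oscillator. They treated the imperfect Bose gas and a truncated Bogoliubov Hamiltonian. Both models have explicitly known quasi-free states, and the limiting dynamics was defined through commutators. Their paper [MV2] extends the construction to spin systems, using clustering assumptions or mean-field solvability.

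For the untruncated Bose Hamiltonian, the best earlier results are of two kinds.

* **Volume tied to the coupling.** The Bogoliubov spectrum was derived in mean-field limits [S, DN], in the Gross–Pitaevskii limit [BBCS], and somewhat beyond it [BCS]. In the Gross–Pitaevskii limit there are also a central limit theorem [RS] and a quasi-free approximation of the dynamics [COS].
* **Thermodynamic limit.** The Lee–Huang–Yang corrections to the energy and free energy are known; see [FS, HHNST] and their references. Two recent preprints [O1, O2] prove Bogoliubov's depletion formula, and [O2] identifies the weak limit of the hard-sphere momentum distribution. Their proofs compare the state locally with a quadratic vacuum, and their theorems concern the equal-time one-body density matrix. The dispersion relation has been studied perturbatively; see [DP].

We prove the Michoel–Verbeure theorem for the full Hamiltonian and its actual unitary group, with no upper bound on the volume. To our knowledge this is also the first derivation of Bogoliubov's phonon dynamics and dynamic structure factor for the dilute gas in the thermodynamic limit.

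Apart from textbook facts, the only input is the upper bound on the total depletion from [O1, O2]. The proof has three steps.

1. We show that local limits of the state are invariant under the Bogoliubov flow.
2. The uncertainty principle then bounds the occupation of each momentum from below, in the spirit of [PS]. These lower bounds already add up to the total depletion, so they are equalities.
3. We recover the dynamics from the state through its Dirichlet form, an idea going back to Araki [A].

The limit of zero momentum is taken after the dilute limit. We make no claim about that limit at fixed density, and we do not exclude low eigenvalues carrying vanishing spectral weight.

## 2. Setting and results

Take $\hbar=2m=1$. The potential $V$, of scattering length $\mathfrak a>0$ and range $R$, is either

* **(B)** bounded, nonnegative, radial and compactly supported; or
* **(H)** the hard-sphere potential.

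At density $\rho$, put $n=\rho^{-1/2}$. Measure lengths in units of $\rho^{-1/2}$ and energies in units of $\rho$. On the torus $\Lambda$ of side $L$ the Hamiltonian becomes
$$H_N=-\sum_i\Delta_i+\sum_{i<j}v(x_i-x_j),\qquad v(x)=n^2V(nx),\qquad N=n|\Lambda|.$$
Let $e_N$ be its ground-state energy and $K=H_N-e_N$.

In case (B), $\Psi$ is the normalized positive ground state. In case (H), $\Psi$ is any limit point, as $j\to\infty$ at fixed $N$ and $\Lambda$, of the ground states for $V=j1_{|x|\le\mathfrak a}$. It is a translation-invariant hard-sphere ground state. Functions of $K$ are then extended by zero to the forbidden configurations.

Let $a_x$ be the annihilation operator at the position $x$, let $a(f)=\int\bar f(x)a_x\,dx$, and set
$$\alpha=\frac1{\sqrt n\,|\Lambda|}\int a_x\,dx,\qquad c_x=a_x-\sqrt n\,\alpha .$$
Thus $N\alpha^*\alpha$ counts condensed particles, $[\alpha,\alpha^*]=1/N$, and $c_x$ commutes with $\alpha$ and $\alpha^*$. The number $\|c_0\Psi\|^2$ is the density of uncondensed particles.

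**Depletion theorem** ([O1, Theorem 1.1], [O2, Corollary 1.2]). *In cases (B) and (H), uniformly over ground states,*
$$\lim_{\rho\to0}\limsup_{N\to\infty}\left|\frac{1-\|\alpha\Psi\|^2}{\sqrt{\rho\mathfrak a^3}}-\frac8{3\sqrt\pi}\right|=0 .$$

Consequently there is a threshold $N_0(\rho)$ such that every sequence with $\rho\to0$ and $N\ge N_0(\rho)$ satisfies
$$L\ge n,\qquad \limsup\|c_0\Psi\|^2\le D:=\frac{8\mathfrak a^{3/2}}{3\sqrt\pi}.\tag{D}$$
**All limits below are along an arbitrary sequence with $n\to\infty$ that satisfies (D).** They therefore include the thermodynamic limit followed by the dilute limit. We write $\Phi\simeq\Phi'$ if $\|\Phi-\Phi'\|\to0$.

For real $f$ of mean zero, define the density and order-parameter fluctuations
$$X(f)=n^{-1/2}\sum_lf(x_l),\qquad A(f)=\tfrac i2\big(b^*(f)-b(f)\big),\qquad b(f)=\alpha^*a(f).$$
The factor $\alpha^*$ fixes the phase relative to the condensate. We extend $X$ complex-linearly. Put
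$$\mu=8\pi\mathfrak a,\qquad E(k)=|k|\sqrt{k^2+2\mu},\qquad S(k)=k^2/E(k).$$
Functions of $k$ act as Fourier multipliers. Let $\mathcal D=\{f:\hat f\in C_c^\infty(\mathbb R^3\setminus\{0\})\}$, where $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$. Functions on $\mathbb R^3$ are periodized when used on $\Lambda$.

**Theorem 1 (fields).** *For every real $f\in\mathcal D$:*

(a) *In the state $\Psi$, $X(f)$ converges in law and in second moment to a centered Gaussian of variance $\langle f,Sf\rangle$.*

(b) *$X(f)\Psi\simeq(b(f)+b^*(f))\Psi$ and $A(f)\Psi\simeq\frac i2X(S^{-1}f)\Psi$.*

(c) *$g(K)X(f)\Psi\simeq X(g(E)f)\Psi$ for every bounded continuous $g$.*

For $q\in\Lambda^*=(2\pi/L)\mathbb Z^3\setminus\{0\}$, let $u_q=\sqrt2\cos(q\cdot x)$ if $q$ is lexicographically positive, and $u_q=\sqrt2\sin(q\cdot x)$ otherwise. Up to normalization, the modes of [MV1] are
$$X_q=X(|\Lambda|^{-1/2}u_q),\qquad A_q=A(|\Lambda|^{-1/2}u_q).$$

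Consider distinct $q_1,\dots,q_d\in\Lambda^*$ with $q_j\to k_j\ne0$. Write $\mathbf X=(X_{q_j})_j$, $\mathbf A=(A_{q_j})_j$, $S_j=S(k_j)$ and $E_j=E(k_j)$. Let $\mathfrak H$ be the $L^2$ space of independent centered Gaussians $z_1,\dots,z_d$ with variances $S_j$. On $\mathfrak H$ set
$$\hat A_j=-i\partial_j+\frac{iz_j}{2S_j},$$
$$\hat K=\sum_j\big(-k_j^2\partial_j^2+E_jz_j\partial_j\big)=\sum_j\Big(k_j^2\hat A_j^2+\frac{k_j^2+2\mu}4z_j^2-\frac{E_j}2\Big).$$
These are independent oscillators with $[z_j,\hat A_j]=i$, frequencies $E_j$ and ground state $1$.

For a sequence $\Phi$ of $N$-particle vectors and $F\in\mathfrak H$, write $\Phi\rightsquigarrow F$ if
$$\|\Phi-G(\mathbf X)\Psi\|\to\|F-G\|_{\mathfrak H}\qquad\text{for all }G\in C_c^\infty(\mathbb R^d).$$

**Theorem 2 (normal coordinates).** *There are sets $\mathcal G=-\mathcal G\subset\Lambda^*$ with*
$$|\Lambda|^{-1}\#\{q\in\Lambda^*\setminus\mathcal G:|q|\le r\}\to0\qquad\text{for every }r,$$
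*such that the following hold whenever the $q_j$ above belong to $\mathcal G$.*

(a) *$F(\mathbf X)\Psi\rightsquigarrow F$ for every bounded continuous $F$. If $\Phi\rightsquigarrow F$ and $\Phi'\rightsquigarrow F'$, then $\langle\Phi,\Phi'\rangle\to\langle F,F'\rangle$.*

(b) *If $\Phi\rightsquigarrow F$, then for all $\xi,\eta\in\mathbb R^d$ and $t\in\mathbb R$,*
$$e^{i(\xi\cdot\mathbf X+\eta\cdot\mathbf A)}\Phi\rightsquigarrow e^{i(\xi\cdot z+\eta\cdot\hat A)}F,\qquad e^{-itK}\Phi\rightsquigarrow e^{-it\hat K}F.$$

(c) *The dynamic structure factor, that is, the spectral measure of $K$ in $X_{q_j}\Psi$, converges weakly to $S_j\delta_{E_j}$.*

Hence all multi-time correlations of Weyl operators converge to those of the oscillators.

**Corollary 3 (Goldstone limit).** *Let $\mathcal G\ni q\to k\neq0$. Put $\tilde X=|k|^{-1/2}X_q$ and $\tilde A=|k|^{1/2}A_q$, and evolve with $K/E(k)$. As $k\to0$, the limiting multi-time Weyl correlations tend to the ground-state correlations of*
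$$\tilde H=\sigma^{-1}\tilde A^2+\tfrac\sigma4\tilde X^2,\qquad[\tilde X,\tilde A]=i,\qquad\sigma=\sqrt{16\pi\mathfrak a}.$$

Indeed, up to a constant, $\hat K/E(k)$ has this form with $\sigma$ replaced by $\sqrt{k^2+2\mu}$, and the correlations depend continuously on that parameter. This is the oscillator of [MV1, Section 4]. In physical units, their constant $(2\rho_0\int V)^{1/2}$, with $\rho_0$ the condensate density, is replaced by the sound velocity $(16\pi\mathfrak a\rho)^{1/2}$.

## 3. A priori bounds

We first prove Theorem 1, with $g(\omega)=e^{-\omega}$ in (c), for bounded radial potentials $V_n$ that may vary along the sequence. We assume that they have range at most $R$, that $V_n\ge V_*$ for a fixed $V_*$ of type (B), and that their scattering lengths $\mathfrak a_n$ tend to $\mathfrak a$. No constant will depend on $\|V_n\|_\infty$ or on $L$.

This also covers (H). At fixed $N$ and $\Lambda$, the soft-sphere forms increase to the hard-sphere form. Their compact resolvents therefore converge in norm. For each member of the sequence choose $j\ge n$ so that both the ground state and $e^{-K}$ are within $N^{-2}$ of their hard-sphere limits. The operators $X(f)$, $b(f)$ and $N\alpha^*\alpha$ have norm $O(N)$. Thus (D) passes to the soft spheres, and the conclusions pass back.

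All vectors below have at most $N$ condensed particles, so $\alpha$ acts on them as a contraction. By (D), $\|\alpha^j\Psi\|\to1$ for each fixed $j$.

On $\Lambda$ define
$$h=-2\Delta+v,\quad F_t=e^{-th}1,\quad U_t=e^{-th}v,\quad m(t)=\int U_t=\int vF_t,\quad I(t)=\int_0^tm(s)\,ds .$$
Since $1-F_t=\int_0^tU_s\,ds$ and $U_s\ge0$, the function $m$ is nonincreasing.

**Lemma 4.** *If $t=t_n\in[1/n,1]$, then $nm(t)\to\mu$ and $nI(t)/t\to\mu$.*

*Proof.* Let $1-\omega_0$ be the zero-energy scattering solution for $v$. Let $\omega$ be $\omega_0$ times a fixed smooth cutoff that equals $1$ for $|x|\le1/2$ and $0$ for $|x|\ge1$. Then
$$0\le\omega\le\frac R{n|x|},\qquad|h(1-\omega)|\le\frac Cn,\qquad\int v(1-\omega)=\frac{8\pi\mathfrak a_n}n.$$
Because $U_s-v=-h(1-F_s)$, for $s\le t$ we have
$$\int U_s(1-\omega)=8\pi\mathfrak a_n/n+O(I(t)/n).\tag{1}$$
Splitting at $|x|=n^{-3/4}$ gives $\int(1-F_t)\omega\le Cn^{-5/2}+Cn^{-1/4}I(t)$. Integrating (1) over $s$ therefore yields $nI(t)/t\to\mu$. Finally, $\int U_t(1-\omega)\le m(t)\le I(t)/t$. ∎

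The next proof combines a Schrödinger inequality [HO] with the insertion and cell arguments of Dyson and Lieb–Yngvason (see [LSSY]). Related density bounds are used in [O1, O2].

**Lemma 5.** *Let $u_k(x_1,\dots,x_k)=\|a_{x_1}\cdots a_{x_k}\Psi\|$. For $1\le k\le n$ we have $u_k\le(Cn)^{k/2}$. For $2\le k\le n$ we also have*
$$u_k\le(Cn)^{k/2}F_1(x_1-x_2).$$

*Proof. Step 1: a subsolution inequality.* For $l\le N$, multiply the $(l-1)$-particle ground state by
$$\min\Big\{1,\big(nR^{-1}\min_{i<l}|x_l-x_i|-1\big)_+\Big\}.$$
The product has squared norm at least $|\Lambda|/2$. The form of $H_l-e_{l-1}$ on it is at most $Cl/n\le C|\Lambda|$. Bosonic and unrestricted ground-state energies agree, so $0\le e_l-e_{l-1}\le\lambda$ for a constant $\lambda$.

The Feynman–Kac formula gives $\Psi\le e^{te_N}(e^{-tH_k}\otimes e^{-tH_{N-k}})\Psi$ pointwise. Taking norms in the last $N-k$ variables,
$$u_k\le e^{\lambda kt}e^{-tH_k}u_k\qquad(k\le N).\tag{2}$$
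Hence $(H_k-\lambda k)u_k\le0$ weakly. Put $w=e^{-\sum|x_i|}u_k$ and test with $e^{-2\sum|x_i|}u_k$. This gives
$$\langle w,H_kw\rangle\le(\lambda+1)k\|w\|^2.\tag{3}$$

*Step 2: $w$ is spread out.* Let $Q$ be a cube of side $s\ge2R/n$, let $y\in Q$, and let $v_*=n^2V_*(n\,\cdot)$. Then $\int_Qv_*(x-y)\,dx\ge c/n$ and $\|v_*\|_{3/2}\le C$. Sobolev's inequality, applied to $g$ minus its mean $g_Q$, gives
$$|g_Q|^2\le Cn\int_Q\big(|\nabla g|^2+v_*(x-y)|g|^2\big).$$
With Poincaré's inequality,
$$\int_Q|g|^2\le C(ns^3+s^2)\int_Q\big(|\nabla g|^2+v(x-y)|g|^2\big).\tag{4}$$

Fix $r\ge1$. Cover $\{|x|\le r\}$ by at most $(3r)^3Tn$ disjoint cubes of side $s=(Tn)^{-1/3}$. For each assignment of particles to cubes, form $\lfloor l/2\rfloor$ disjoint pairs in every cube containing $l$ particles. Apply (4) to one member of each pair. If the constant $T\ge1$ is large enough, (3) shows that under the probability density $w^2/\|w\|^2$,
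$$\mathbb E\,\#\{i:|x_i|\le r\}\le k/4+(3r)^3Tn.$$
Take $k=\lceil4(3r)^3Tn\rceil$. Then $\mathbb E\sum|x_i|\ge rk/2$, and Jensen's inequality gives
$$\int e^{-2\sum|x_i|}u_k^2\le e^{-rk/2}\int e^{-\sum|x_i|}u_k^2.\tag{5}$$

*Step 3: moments.* Let $M_k$ be the $k$-th moment, under $\Psi^2$, of the number of particles in a unit ball. By Minkowski's inequality and translation invariance, the last integral in (5) is at most $C_1^kM_k$, with $C_1$ an absolute constant. The left side is at least $e^{-2k}$ times the corresponding factorial moment, hence at least $e^{-2k}(2^{-k}M_k-k^k)$.

Choose $r$ with $C_1e^{2-r/2}\le1/4$. Then $M_k\le(4k)^k$, and so $M_j\le(Cn)^j$ for all $j\le n$. Now (2), Jensen's inequality and Hölder's inequality give
$$u_j^2\le e^{2\lambda j}e^{\Delta}(u_j^2)\le C^jM_j\le(Cn)^j.$$
For the second bound, insert this into (2) and use $e^{-H_j}1\le F_1(x_1-x_2)$. ∎

Since $\sqrt n\,\alpha$ is an average of the $a_x$, the first bound also holds with $c$ in place of $a$. The commutation relations give
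$$\Big\|\int g(x)c_x^*\Phi\,dx\Big\|\le\|g\|_2\|\Phi\|+\Big\|\int\bar g(x)c_x\Phi\,dx\Big\|.\tag{6}$$
For a sequence of vectors $\Phi$, define the seminorm
$$[\Phi]=\limsup\Big(\frac1n\sup_B\int_B\|c_y\Phi\|^2dy\Big)^{1/2},$$
where $B$ ranges over unit balls.

**Lemma 6.** *Let $\Phi$ be a fixed linear combination of $c_0\Psi$, $a(f)\Psi$ and $\alpha^2a^*(g)\Psi$, with $f,g\in\mathcal D$. Then $[\Phi]\le C\limsup\|\Phi\|$, where $C$ is independent of $f$, $g$ and the coefficients.*

*Proof.* Let $k=\lfloor n/2\rfloor$. By Lemma 5 and (6),
$$\|c_{y_1}\cdots c_{y_k}\Phi\|^2\le C_\Phi\, n\,(C_0n)^k,$$
with $C_0\ge1$ independent of $\Phi$.

Factor out the condensed particles from $\Phi$. The squared moduli of the remaining wave functions define a measure of mass $\|\Phi\|^2$ on finite configurations. Its correlation functions are $\|c_{y_1}\cdots c_{y_j}\Phi\|^2$. Let $\Xi$ count the points in $B$, and let $T=4C_0|B|$. Integrating
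$$\Xi\le Tn+Tn\Big(\frac2{Tn}\Big)^k\,\Xi(\Xi-1)\cdots(\Xi-k+1)$$
gives $\int_B\|c_y\Phi\|^2dy\le Tn\|\Phi\|^2+TC_\Phi n^22^{-k}$. ∎

## 4. Linearizing the interaction

Put $\Theta_y=\int v(x-y)a_xa_y\,dx$ and $\|\Phi\|_+=\|\Phi\|+\sup_x\|c_x\Phi\|$.

**Lemma 7.** *For every Schwartz function $f$,*
$$\sqrt n\int f(y)\Theta_y\,dy=\sqrt n\,\mu_n\Big(\int f\Big)\alpha^2+2\mu\,\alpha\int f(y)c_y\,dy+Z+Z'.\tag{7}$$
*Here $\mu_n\to\mu$, the operators $Z,Z'$ are quadratic in annihilation operators, $Z'\Psi\simeq0$, and*
$$|\langle\Phi',Z\Phi\rangle|\le Cn^{-1/20}\|\Phi'\|_+\|\Phi\|_+ .$$
*Moreover, uniformly in $y$,*
$$\Theta_y\Psi\simeq\mu\alpha^2\Psi.\tag{8}$$

*Proof.* Let $\tau=n^{-3/5}$, $T_0(x,y)=v(x-y)f(y)$ and $T_t=e^{-tH_2}T_0$. Then $\|T_t\|_1\le Cm(t)$ and $|T_t(x,y)|\le CU_t(x-y)$. Hence both marginals of $|T_t|$ have $L^1$ and $L^2$ norms at most $Cm(t)$.

*Step 1: replacing $T_0$ by $T_\tau$.* Write $\psi_{xy}=a_xa_y\Psi$ and $\psi[T]=\iint T(x,y)\psi_{xy}$. Put $\mathcal A=H_{N-2}-e_{N-2}+1\ge1$ and $w_x=\int v(x-z)a_z^*a_z\,dz$. The Schrödinger equation reads
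$$(H_2+\mathcal A)\psi=s,\qquad s_{xy}=(e_N-e_{N-2}+1-w_x-w_y)\psi_{xy}.$$

We claim that $\|s[T_t]\|\le Cnm(t)$. For the scalar term this follows from Lemma 5. The $w_x$ term is $\int a_z^*\Phi_z\,dz$, where $\Phi_z=\iint T_t(x,y)v(x-z)a_z\psi_{xy}$. Let $r$ be the convolution of $vF_1$ with the $x$-marginal of $|T_t|$. Then $\|r\|_1+\|r\|_2\le Cm(t)/n$, and Lemma 5 gives
$$\Big\|\int a_z^*\Phi_z\,dz\Big\|^2=\int\|\Phi_z\|^2+\iint\langle a_{z'}\Phi_z,a_z\Phi_{z'}\rangle\le Cn^3\|r\|_2^2+Cn^4\|r\|_1^2.$$
The $w_y$ term is treated in the same way. This proves the claim.

Solving the equation, we have
$$\psi[T_0]=\int_0^\infty e^{-t\mathcal A}s[T_t]\,dt,\qquad\psi[T_\tau]=\int_\tau^\infty e^{-(t-\tau)\mathcal A}s[T_t]\,dt.$$
The spectral theorem gives $\|e^{-t\mathcal A}-e^{-(t+\tau)\mathcal A}\|\le Ce^{-t/2}\min(1,\tau/t)$. By Lemma 4,
$$\|\psi[T_0-T_\tau]\|\le CnI(\tau)+Cnm(\tau)\,\tau\log n=o(n^{-1/2}).$$

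*Step 2: expansion.* Insert $a_xa_y=n\alpha^2+\sqrt n\,\alpha(c_x+c_y)+c_xc_y$ into $\sqrt n\iint T_\tau a_xa_y$. The first term gives the first term of (7), with $\mu_n=nm(\tau)$.

By translation covariance, the marginals of $nT_\tau$ are $\kappa_1*f$ and $\kappa_2*f$, where the $\kappa_i$ are positive measures of mass $\mu_n$. These measures concentrate at $0$. To see this, take for the moment $f\ge0$ of integral one, supported in $|x|\le\varepsilon$. Take a smooth $g\ge0$ that vanishes for $|x|\le2\varepsilon$ and equals $1$ for $|x|\ge3\varepsilon$. With $g$ in either variable, $\iint T_tg$ vanishes at $t=0$ and has derivative at most $\|\Delta g\|_\infty m(t)$. Therefore
$$\kappa_i(|x|\ge4\varepsilon)\le C_\varepsilon nI(\tau)\to0 .$$
It follows that $\|\kappa_i*f-\mu f\|_1\to0$ for every Schwartz $f$. By (D), this error can be put into $Z'$, together with the error from Step 1.

What remains is $Z=\sqrt n\iint T_\tau c_xc_y$. Since $|T_\tau|\le e^{\tau\Delta/2}|T_{\tau/2}|$,
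$$\sqrt n\int\big(\|T_\tau(\cdot,y)\|_2+\|T_\tau(\cdot,y)\|_1\big)dy\le C\sqrt n\,\tau^{-3/4}m(\tau/2)\le Cn^{-1/20}.$$
Moving $c_x$ onto $\Phi'$ and using (6) proves the bound on $Z$.

*Step 3: proof of (8).* The overlap $\langle\alpha^2\Psi,\Theta_y\Psi\rangle$ does not depend on $y$. By (7) with $\int f=1$, it tends to $\mu$. It therefore suffices to show that $\limsup\|\Theta_0\Psi\|\le\mu$.

For fixed $t\in(0,1]$, (2) gives
$$\|\Theta_0\Psi\|\le e^{2\lambda t}\int U_t(x)\big(n+C\sqrt n+\|c_xc_0\Psi\|\big)dx.$$
By Lemma 6 and $U_t\le e^{t\Delta}U_{t/2}$, the last summand contributes $O_t(n^{-1/2})$. So the limsup is at most $e^{2\lambda t}\mu$. Let $t\to0$. ∎

## 5. Identifying the state

### 5.1 An auxiliary state with broken symmetry

On Fock space let $H=\bigoplus_lH_l$ and $\mathcal K=H-e_N-\mu(\mathcal N-N)$, where $\mathcal N$ is the number operator. We have
$$[\alpha^j,H]=\frac j{\sqrt{N|\Lambda|}}\int a_y^*\Theta_y\,dy\;\alpha^{j-1}+\binom j2\frac1{N|\Lambda|}\int\Theta_y\,dy\;\alpha^{j-2}.$$
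For vectors with fewer than $N$ particles, duality gives $\|\int a_y^*\Phi_y\,dy\|\le\sqrt{N|\Lambda|}\sup_y\|\Phi_y\|$. By (8),
$$[\alpha^j,H]\Psi\simeq j\mu\,\alpha^*\alpha^{j+1}\Psi\simeq j\mu\,\alpha^j\Psi .$$
That is, $\mathcal K\alpha^j\Psi\simeq0$. Let $M\to\infty$ sufficiently slowly and set
$$\Omega=M^{-1/2}\sum_{j=0}^{M-1}\alpha^j\Psi .$$
The summands are orthogonal, so
$$\|\Omega\|\to1,\qquad\mathcal K\Omega\simeq0,\qquad\alpha\Omega\simeq\alpha^*\alpha\Omega\simeq\Omega.\tag{9}$$
Also $\|O\Omega\|\le\|O\Psi\|$ for every homogeneous polynomial $O$ in annihilation operators. Thus (D) and Lemmas 5 and 7 apply to $\Omega$.

### 5.2 Stationarity

For complex $f\in\mathcal D$ let $W(f)=e^{a^*(f)-a(f)}$. This operator commutes with $\alpha$ and $\alpha^*$. Let $f_t\in\mathcal D$ solve the Bogoliubov equation
$$i\dot f_t=(-\Delta+\mu)f_t+\mu\bar f_t,\qquad f_0=f.\tag{10}$$

**Lemma 8.** *For each $t$, $\ \langle\Omega,(W(f_t)-W(f))\Omega\rangle\to0$.*

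*Proof.* Write $W=W(f)$. By (9), $\langle\mathcal K\Omega,W\Omega\rangle-\langle\Omega,W\mathcal K\Omega\rangle\to0$. Since $a_xW=W(a_x+f(x))$, this difference equals $\mathcal T(f)-\overline{\mathcal T(-f)}$, where
$$\mathcal T(f)=\langle a((-\Delta-\mu)f)\Omega,W\Omega\rangle+\iint v(x-y)f(x)\big\langle a_xa_y\Omega,\,W\big(\sqrt n\alpha+c_y+\tfrac12f(y)\big)\Omega\big\rangle.$$

For the term containing $\sqrt n\alpha$, apply (7) to $\bar f$. Since $\int f=0$ and $\|W\alpha\Omega\|_+\le C$, this term equals
$$2\mu\langle\alpha\,a(f)\Omega,W\alpha\Omega\rangle+o(1)=2\mu\langle a(f)\Omega,W\Omega\rangle+o(1).$$
In the other two terms, replacing $f(x)$ by $f(y)$ costs $O(1/n)$, by Lemmas 4 and 5. Then (8) and (9) replace $\Theta_y\Omega$ by $\mu\Omega$. Writing $\langle\cdot\rangle$ for expectation in $\Omega$, we get
$$\mathcal T(f)=\big\langle a^*((-\Delta+\mu)f)W\big\rangle+\mu\langle Wa(\bar f)\rangle+\tfrac\mu2\langle W\rangle\!\int\! f^2+o(1).$$
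With $g=(-\Delta+\mu)f+\mu\bar f$, it follows that
$$\langle a^*(g)W+Wa(g)\rangle-i\,\mathrm{Im}\langle f,g\rangle\,\langle W\rangle\to0.$$

Differentiating $W(f)=e^{-\|f\|^2/2}e^{a^*(f)}e^{-a(f)}$ shows that the left side is $i\frac d{dt}\langle W(f_t)\rangle$ at $t=0$. The same argument applies at every $t$. By (D), the derivative is bounded uniformly on compact time intervals. Dominated convergence finishes the proof. ∎

### 5.3 Saturating the uncertainty principle

For real $f\in\mathcal D$ put $\mathsf x(f)=a(f)+a^*(f)$ and $\mathsf p(f)=i(a^*(f)-a(f))$. We claim that
$$\liminf\|\mathsf x(f)\Omega\|^2\ge\langle f,Sf\rangle,\qquad\liminf\|\mathsf p(f)\Omega\|^2\ge\langle f,S^{-1}f\rangle.\tag{11}$$

Along any free ultrafilter, $\langle\Omega,W(\cdot)\Omega\rangle$ converges to a state on the Weyl algebra over $\mathcal D$. Its cyclic vector $\Omega_\infty$ satisfies, for all $f\in\mathcal D$,
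$$\|(W(sf)-1)\Omega_\infty\|\le|s|\lim\|(a^*(f)-a(f))\Omega\|\le C|s|(\|f\|_1+\|f\|_2).\tag{12}$$
So the state is regular, and by the spectral theorem $Jf=\partial_sW(sf)\Omega_\infty|_{s=0}$ exists. The Weyl relations show that $J$ is real-linear and that $\mathrm{Im}\langle Jf,Jg\rangle=\mathrm{Im}\langle f,g\rangle$.

The form $Q(f,g)=\mathrm{Re}\langle Jf,Jg\rangle$ is continuous in $L^1\cap L^2$ and translation invariant. Hence real even multipliers that are smooth away from $0$ are symmetric for $Q$: on any two elements of $\mathcal D$ they act as convolution with a real even Schwartz function.

By Lemma 8, $Q$ is also invariant under the flow (10). Differentiating this invariance on the pair $(f,ig)$, with $f,g$ real, gives the virial identity
$$Q\big(i(k^2+2\mu)f,\,ig\big)=Q(f,k^2g).$$
Since $S^2=k^2/(k^2+2\mu)$, it follows that $\|J(if)\|=\|J(Sf)\|$. By Cauchy–Schwarz,
$$\langle f,Sf\rangle=|\mathrm{Im}\langle J(if),J(Sf)\rangle|\le\|J(if)\|^2=\|J(Sf)\|^2 .$$
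Together with (12), this proves (11).

Let $\nu_n$ be the measure giving each $q\in\Lambda^*$ its occupation number in $\Psi$ divided by $|\Lambda|$. It is even and has mass $\|c_0\Psi\|^2$. For real $f$,
$$\|\mathsf x(f)\Omega\|^2+\|\mathsf p(f)\Omega\|^2-2\|f\|^2\|\Omega\|^2=4\|a(f)\Omega\|^2\le4\|a(f)\Psi\|^2=4\int|\hat f|^2d\nu_n.\tag{13}$$
By (11), every vague limit of $\nu_n$ on $\mathbb R^3\setminus\{0\}$ dominates
$$d\nu=\frac{S+S^{-1}-2}4\,\frac{dk}{(2\pi)^3}.$$
The mass of $\nu$ is Bogoliubov's integral $(\mu/2)^{3/2}/(3\pi^2)$, which equals $D$. Thus (D) forces $\nu_n\to\nu$ against all bounded continuous functions. It also forces asymptotic equality in (11) and (13). Since $[\mathsf x(f),\mathsf p(g)]=2i\langle f,g\rangle$, we obtain
$$\|\mathsf x(f)\Omega\|^2\to\langle f,Sf\rangle,\qquad(\mathsf x(f)+i\mathsf p(Sf))\Omega\simeq0.\tag{14}$$
We also obtain
$$\inf_{f\in\mathcal D\text{ real}}\ \lim\|c_0\Psi-a(f)\Psi\|^2=\inf_f\int|1-\hat f|^2d\nu=0.\tag{15}$$

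### 5.4 Return to the ground state

From now on, test functions are real. Put $\mathcal M=M^{-1}\sum_{j<M}\alpha^{*j}\alpha^j$, so that $\mathcal M\ge0$ and $1-\mathcal M\ge\frac12(1-\alpha^*\alpha)\ge0$. We have
$$\langle a(f)\Omega,a(g)\Omega\rangle=\langle a(f)\Psi,\mathcal Ma(g)\Psi\rangle,$$
$$\langle a^*(f)\Omega,a(g)\Omega\rangle=\langle\alpha^2a^*(f)\Psi,\mathcal Ma(g)\Psi\rangle+O(1/M).$$
Asymptotic equality in (13) therefore gives
$$\mathcal Ma(f)\Psi\simeq\alpha^*\alpha\,a(f)\Psi\simeq a(f)\Psi.\tag{16}$$
So the two-point functions of $b,b^*$ in $\Psi$ agree, up to $o(1)$, with those of $a,a^*$ in $\Omega$. Hence (14) becomes
$$\|(b(f)+b^*(f))\Psi\|^2\to\langle f,Sf\rangle,\qquad(b(f)+b^*(f))\Psi\simeq(b^*(Sf)-b(Sf))\Psi.\tag{17}$$

It remains to control the difference
$$X(f)-b(f)-b^*(f)=n^{-1/2}\int f(x)c_x^*c_x\,dx.$$
Let $\gamma=(1-S)/(1+S)$. Applying $\alpha$ to (17) and using (16) gives $a(f)\Psi\simeq-\alpha^2a^*(\gamma f)\Psi$. By (6) and (D), $\|c_ya^*(g)\Psi\|\le\|c_ya(g)\Psi\|+C_g$. Lemma 6 now yields
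$$[a(f)\Psi]\le[a^*(\gamma f)\Psi]\le[a(\gamma f)\Psi]\le\dots\le[a(\gamma^jf)\Psi]\le C\|\gamma^j\hat f\|_\infty .$$
Since $0<\gamma<1$ on the compact support of $\hat f$, we conclude that $[a(f)\Psi]=0$. By (15) and Lemma 6, $[c_0\Psi]=0$ as well. Therefore
$$\Big\|\int fc_x^*c_x\Psi\,dx\Big\|^2\le\int f^2\|c_x\Psi\|^2+\iint|f(x)f(y)|\,\|c_yc_x\Psi\|^2=o(n).$$
With (17), this proves Theorem 1(b) and the convergence of second moments in (a).

## 6. Gaussianity and dynamics

Let $\mathbb E$ denote expectation under $\Psi^2$. The semigroup $P_t=\Psi^{-1}e^{-tK}\Psi$ is symmetric and Markov, with Dirichlet form $\mathcal E(F,G)=\mathbb E\sum_l\nabla_lF\cdot\nabla_lG$.

On configurations $Y$ of $N-1$ particles, define
$$\mathbb Q=(\alpha\Psi)^2\,dY,\qquad\varphi_x=\frac{a_x\Psi}{\sqrt n\,\alpha\Psi}>0.$$
By translation invariance, (D) and $e_N\le\lambda N$,
$$|\Lambda|^{-1}\!\int\varphi_x\,dx=1,\qquad\mathbb Q[\varphi_x^2]=1,\qquad\mathbb Q[(\varphi_x-1)^2]\le C/n,\qquad\mathbb Q[|\nabla_x\varphi_x|^2]\le\lambda.\tag{18}$$
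For a symmetric function $G$ write $G_x=G(x,Y)$. Then $\mathbb E[G]=|\Lambda|^{-1}\int\mathbb Q[G_x\varphi_x^2]\,dx$, and
$$\mathbb E[GX(g)]=\sqrt n\!\int\! g(x)\,\mathbb Q[G_x\varphi_x^2]\,dx,\qquad\langle\Psi,Gb^*(g)\Psi\rangle=\sqrt n\!\int\! g(x)\,\mathbb Q[G_x\varphi_x]\,dx.\tag{19}$$

**Proof of Theorem 1(a).** We verify Stein's identity. The definitions give
$$\langle\Psi,G(b^*(g)-b(g))\Psi\rangle=\frac{\sqrt n}{|\Lambda|}\iint g(x)\,\mathbb Q[(G_x-G_y)\varphi_x\varphi_y]\,dx\,dy.$$
Take $G=e^{isX(f)}$ and $g=Sf$. Then
$$\sqrt n(G_x-G_y)=isf(x)G_x+O(|f(y)|+n^{-1/2}).$$
Also $\mathbb Q[G_x\varphi_x]=\mathbb E[G]+O(n^{-1/2})$, by (18). Using Theorem 1(b), we obtain
$$\mathbb E[X(f)e^{isX(f)}]=is\langle f,Sf\rangle\,\mathbb E[e^{isX(f)}]+o(1),$$
locally uniformly in $s$. Solving this differential equation for the characteristic function proves (a). ∎

Convergence in law and in second moment implies that $X(f)^2$ is uniformly integrable.

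**Lemma 9.** $\ \mathbb Q(\varphi_0<1/2)=o(1/n)$.

*Proof.* Put $\zeta=\sqrt n(\varphi_0-1)=c_0\Psi/\alpha\Psi$. By (16) and Theorem 1(b),
$$a(f)\Psi\simeq\alpha b(f)\Psi\simeq\alpha X(f')\Psi,\qquad f'=\tfrac12(1-S^{-1})f .$$
By (15), $\zeta$ is therefore asymptotically approximated in $L^2(\mathbb Q)$, to any accuracy, by functions
$$\zeta'=|\Lambda|^{-1}\int X(f')_y\,\varphi_y\,dy.$$
Such a function differs from every $X(f')_y$ by $O(n^{-1/2})$. Moreover, $\mathbb Q$ is dominated by the $(N-1)$-particle marginal of $\Psi^2$, since $|\Lambda|^{-1}\int\varphi_y^2\,dy\ge1$. Hence $\zeta'^2$, and then $\zeta^2$, are uniformly integrable under $\mathbb Q$. Finally,
$$n\,\mathbb Q(\varphi_0<1/2)\le4\,\mathbb Q\big[\zeta^21_{|\zeta|>\sqrt n/2}\big]\to0.\qquad∎$$

**Lemma 10.** *There are numbers $\varepsilon_n(f)\to0$ such that every real symmetric $G\in H^1$ with $|G|\le1$ satisfies*
$$\big|\mathcal E(X(f),G)-\mathbb E[X(Ef)G]\big|\le\varepsilon_n(f)\big(1+\mathcal E(G,G)^{1/2}\big).$$
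*They are uniformly bounded on each family $\{e^{-sE}f:0\le s\le1\}$.*

*Proof.* We have
$$\mathcal E(X(f),G)=\sqrt n\!\int\!\nabla f\cdot\mathbb Q[\varphi_x^2\nabla_xG_x]\,dx,\qquad\mathcal E(G,G)=n\!\int\!\mathbb Q[\varphi_x^2|\nabla_xG_x|^2]\,dx.$$
Put $\theta=\min(2\varphi,1)$. Checking the cases $\varphi\le1/2$ and $\varphi\ge1/2$ shows that
$$|\varphi^2-\theta|\le3\varphi|\varphi-1|,\qquad|\theta-(2\varphi-\varphi^2)|\le(\varphi-1)^2.$$

By (18) and Cauchy–Schwarz, replacing $\varphi^2$ by $\theta$ in $\mathcal E(X(f),G)$ costs at most $Cn^{-1/2}\mathcal E(G,G)^{1/2}$.

Next integrate by parts in $x$. By Lemma 9, the term containing $\nabla\theta$ is at most
$$2\sqrt n\,\|\nabla f\|_1\,\lambda^{1/2}\,\mathbb Q(\varphi_0<1/2)^{1/2}=o(1).$$
The other term is $\sqrt n\int g\,\mathbb Q[G_x\theta_x]\,dx$, with $g=-\Delta f$. Replacing $\theta$ by $2\varphi-\varphi^2$ costs $O(n^{-1/2})$. By (19) and Theorem 1(b), the result is
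$$\langle G\Psi,(2b^*(g)-X(g))\Psi\rangle=\mathbb E[G\,X(S^{-1}g)]+o(1),$$
and $S^{-1}g=Ef$. By (D), (6) and Lemma 6, all the error coefficients are bounded by Schwartz seminorms of $f$ and $Ef$. This gives the last assertion. ∎

**Proof of Theorem 1(c).** Let $G$ be real and symmetric with $|G|\le1$. Then $|P_sG|\le1$ and $\mathcal E(P_sG,P_sG)\le1/s$. With $f_s=e^{-(1-s)E}f$, Lemma 10 gives
$$\Big|\frac d{ds}\mathbb E[X(f_s)P_sG]\Big|\le\varepsilon_n(f_s)(1+s^{-1/2}).$$
Integrate over $0<s<1$ and take the supremum over $G$. By dominated convergence,
$$\mathbb E\,|P_1X(f)-X(e^{-E}f)|\to0.$$
Both terms have uniformly integrable squares, because $P_1$ contracts $L^2$ and $L^\infty$. The convergence therefore holds in $L^2$:
$$e^{-K}X(f)\Psi\simeq X(e^{-E}f)\Psi.\tag{20}$$

By the reduction in Section 3, (a), (b) and (20) now hold in both cases (B) and (H). The rest of the paper applies directly to both.

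Iterating (20) proves (c) for polynomials in $e^{-\omega}$. Vectors of different total momentum are orthogonal, so $\|X(g(E)f)\Psi\|\le\|g\|_\infty\|X(f)\Psi\|$. Uniform approximation then gives (c) for $g\in C_0[0,\infty)$. For bounded continuous $g$, apply this case to $g(\omega)e^{-\omega}$ and the test function $e^Ef$, and use (20). ∎

## 7. Proof of Theorem 2

**The good momenta.** Define
$$\delta(q)^2=\Big\|\Big(A_q-\frac{i}{2S(q)}X_q\Big)\Psi\Big\|^2+\big\|(e^{-K}-e^{-E(q)})X_q\Psi\big\|^2 .$$
This function is even, since $u_{-q}$ is a translate of $u_q$. The two error vectors depend linearly on the test function, and their complex-linear extensions send different plane waves to orthogonal vectors. Theorem 1(b) and (20) therefore say that
$$|\Lambda|^{-1}\sum_q|\hat f(q)|^2\delta(q)^2\to0\qquad\text{for every real }f\in\mathcal D.$$
Take $\mathcal G=\{q:\delta(q)\le\varepsilon\}$, with $\varepsilon\to0$ sufficiently slowly. Chebyshev's inequality on an exhausting family of annuli gives the stated bound on the complement.

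Below we abbreviate $X_{q_j},A_{q_j},u_{q_j}$ by $X_j,A_j,u_j$.

**The canonical pairs.** Let $\Pi$ be the one-body projection onto constants. Then
$$X_j=N^{-1/2}\sum_lu_j(x_l),\qquad A_j=\tfrac i2N^{-1/2}\sum_l[u_j,\Pi]_l .$$
By (D), $\Pi_1\Pi_2\Psi\simeq\Psi$. Expanding the squared norm shows that uniformly bounded one-body operators $O$ satisfy
$$N^{-1}\sum_lO_l\Psi\simeq\mathrm{Tr}(\Pi O)\Psi.\tag{21}$$
In particular, $[X_j,A_{j'}]\Psi\simeq i\delta_{jj'}\Psi$. Taking expectations and using $\delta(q_j)\to0$ gives $\|X_j\Psi\|^2\to S_j$.

Double commutators of these operators have norm $O(N^{-1/2})$. Hence
$$A_je^{i\xi\cdot\mathbf X}\Psi=e^{i\xi\cdot\mathbf X}\Big(\xi_j+\frac{iX_j}{2S_j}\Big)\Psi+o(1)(1+|\xi|^2).\tag{22}$$
Pair this with $\Psi$ and use the self-adjointness of $A_j$. The characteristic function $\chi$ of $\mathbf X$ then satisfies $\partial_j\chi=-S_j\xi_j\chi+o(1)$, locally uniformly. So $\mathbf X$ converges in law to $z$. This proves the first statement of (a). The second follows by approximating $F$ and $F'$ by elements of $C_c^\infty$.

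By (a), to show that uniformly bounded operators respect $\rightsquigarrow$, it suffices to check one sequence $\Phi\rightsquigarrow F$ for each $F$ in a dense set. This property is preserved under sums, products and uniform limits of operators.

Fourier inversion in (22) gives $A_jF(\mathbf X)\Psi\simeq(\hat A_jF)(\mathbf X)\Psi$ for $F\in C_c^\infty$. The group $e^{is(\xi\cdot z+\eta\cdot\hat A)}$ preserves $C_c^\infty$. Duhamel's formula now proves the first statement of (b).

**The time evolution.** Since $\delta(q_j)\to0$ and $\|X_j\Psi\|^2\to S_j$, statement (c) holds. The $f$-sum rule gives
$$\langle X_j\Psi,KX_j\Psi\rangle=\mathbb E\sum_l|\nabla_lX_j|^2=q_j^2\to S_jE_j.$$
The function $(\omega-E_j)^2/(\omega+1)-\omega$ is bounded and continuous on $[0,\infty)$. So (c) and the sum rule imply
$$(K+1)^{-1/2}(K-E_j)X_j\Psi\simeq0.\tag{23}$$

For $F\in C_c^\infty$, the chain rule gives
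$$KF(\mathbf X)\Psi=\sum_j\partial_jF(\mathbf X)\,KX_j\Psi-\sum_{j,j'}\partial_j\partial_{j'}F(\mathbf X)\,\Gamma_{jj'}\Psi,$$
where $\Gamma_{jj'}=N^{-1}\sum_l(\nabla u_j\cdot\nabla u_{j'})(x_l)$. These functions are uniformly bounded, and $\Gamma_{jj'}\Psi\simeq k_j^2\delta_{jj'}\Psi$ by (21).

Multiplication by $\partial_jF(\mathbf X)$ is uniformly bounded in the form norm of $K+1$. Indeed, let $J_1$ be real with $|J_1|\le1/2$ and bounded gradient, and put $J_2=(1-J_1^2)^{1/2}$. The localization formula
$$\sum_{i=1}^2\langle J_i\Phi,KJ_i\Phi\rangle=\langle\Phi,K\Phi\rangle+\sum_{i=1}^2\big\||\nabla J_i|\Phi\big\|^2$$
and $K\ge0$ give the bound for $J_1$. The general case follows by linearity. By duality, multiplication by $\partial_jF(\mathbf X)$ is also uniformly bounded in the norm $\|(K+1)^{-1/2}\cdot\|$.

Combining these facts with (23),
$$(K+1)^{-1/2}\big(KF(\mathbf X)-(\hat KF)(\mathbf X)\big)\Psi\simeq0,$$
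and therefore
$$(K+1)^{-1}\big((\hat K+1)F\big)(\mathbf X)\Psi\simeq F(\mathbf X)\Psi .$$
The oscillator Hamiltonian is essentially self-adjoint on $C_c^\infty$, so $(\hat K+1)C_c^\infty$ is dense in $\mathfrak H$. Hence $\Phi\rightsquigarrow F$ implies $(K+1)^{-1}\Phi\rightsquigarrow(\hat K+1)^{-1}F$. By the Stone–Weierstrass theorem, $g(K)\Phi\rightsquigarrow g(\hat K)F$ for every $g\in C_0[0,\infty)$.

Finally, take $g(\omega)=e^{-it\omega}/(\omega+1)$. Since $(\hat K+1)^{-1}$ has dense range, the second statement of (b) follows. ∎

## References

[A] H. Araki, Hamiltonian formalism and the canonical commutation relations in quantum field theory, *J. Math. Phys.* 1 (1960).

[BBCS] C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, Bogoliubov theory in the Gross–Pitaevskii limit, *Acta Math.* 222 (2019).

[BCS] C. Brennecke, M. Caporaletti, B. Schlein, Excitation spectrum for Bose gases beyond the Gross–Pitaevskii regime, *Rev. Math. Phys.* 34 (2022).

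[COS] C. Caraci, J. Oldenburg, B. Schlein, Quantum fluctuations of many-body dynamics around the Gross–Pitaevskii equation, arXiv:2308.11687.

[DN] J. Dereziński, M. Napiórkowski, Excitation spectrum of interacting bosons in the mean-field infinite-volume limit, *Ann. Henri Poincaré* 15 (2014).

[DP] J. Dereziński, L. Pettinari, Phonon dispersion relation in weakly coupled Bose gas beyond Bogoliubov approximation, arXiv:2610.27810.

[FS] S. Fournais, J. P. Solovej, The energy of dilute Bose gases, *Ann. of Math.* 192 (2020).

[HHNST] F. Haberberger, C. Hainzl, P. T. Nam, R. Seiringer, A. Triay, The free energy of dilute Bose gases at low temperatures, arXiv:2304.02405.

[HO] M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, "Schrödinger inequalities" and asymptotic behavior of the electron density of atoms and molecules, *Phys. Rev. A* 16 (1977).

[LSSY] E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, *The Mathematics of the Bose Gas and its Condensation*, Birkhäuser, 2005.

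[MV1] T. Michoel, A. Verbeure, Goldstone boson normal coordinates in interacting Bose gases, arXiv:math-ph/9903003.

[MV2] T. Michoel, A. Verbeure, Goldstone boson normal coordinates, arXiv:math-ph/0001033.

[O1] OpenAI, Quantum depletion for fixed bounded repulsive potentials, preprint, 5 October 2026, github.com/openai/math.

[O2] OpenAI, Quantum depletion and momentum distribution in the dilute hard-sphere Bose gas, preprint, 5 October 2026, github.com/openai/math.

[PS] L. Pitaevskii, S. Stringari, Uncertainty principle, quantum fluctuations, and broken symmetries, *J. Low Temp. Phys.* 85 (1991).

[RS] S. Rademacher, B. Schlein, Central limit theorem for Bose–Einstein condensates, arXiv:1903.00365.

[S] R. Seiringer, The excitation spectrum for weakly interacting bosons, *Commun. Math. Phys.* 306 (2011).
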